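# Holomorphic convexity of linear coverings in arbitrary dimension and characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for holomorphic convexity of a Galois covering whose group is linear over arbitrary fields. It applies to projective manifolds of any dimension, to compact Kähler surfaces, and to nilpotent coverings of all compact Kähler manifolds. The only obstruction is Cousin's phenomenon on a subvariety with virtually abelian monodromy. We deduce the Shafarevich conjecture, in every dimension, for projective manifolds whose fundamental group is linear in positive characteristic.

## 1. Introduction

Let $X$ be a connected compact Kähler manifold, $\rho:\pi_1(X)\to\Gamma$ a surjection, and $X_\rho$ the associated Galois covering. We call $\Gamma$ *linear* if it embeds in a finite product of groups $GL_{N_i}(K_i)$, where the $K_i$ are fields of arbitrary characteristics.

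### Previous results

- **Surfaces.** Suppose that $\dim X=2$ and that $X_\rho$ does not have two ends. Then $X_\rho$ is holomorphically convex if $\rho$ is complex reductive (Katzarkov–Ramachandran [KR], Liu [L1]) or if $\Gamma$ is virtually nilpotent (Liu [L2]). The best result, [Lin, Theorem 3.1], covers every $\Gamma\subset GL_N(\mathbb C)$. Cousin's $\mathbb Z$-coverings of tori show that the condition on ends is needed. In dimension at least three it is not sufficient [L2].
- **Higher dimension.** Eyssidieux [E], Eyssidieux–Katzarkov–Pantev–Ramachandran [EKPR], Campana–Claudon–Eyssidieux [CCE] and Bakker–Brunebarbe–Tsimerman [BBT] treat coverings defined by absolutely constructible, or absolute Hodge, families of complex representations. These are sufficient conditions, which a single representation usually does not satisfy.
- **Positive characteristic.** Deng–Yamanoi [DY, Theorem B] prove that the universal covering of a projective variety is holomorphically convex if $\pi_1$ is linear in characteristic $p$ and the Shafarevich variety has dimension at most two. They announce the general case as future work. I know of no proof of it in the literature.

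### New results

For a map $Z\to X$ with $Z$ connected, let $\Gamma_Z$ be the image of $\pi_1(Z)$ in $\Gamma$. For an irreducible subvariety $W$, we define $\Gamma_W$ using the normalization $W^\nu$.

Suppose that $Z$ is a compact Kähler manifold and that $\Gamma_Z$ is abelian. Let $V_Z\subset H^0(Z,\Omega^1)$ be spanned by the $(1,0)$-parts $a^{1,0}$ of the classes $a\in H^1(\Gamma_Z,\mathbb R)$. Let $T$ be the largest subtorus of $\operatorname{Alb}Z$ on which $V_Z$ vanishes. Put
$$r(Z)=\text{generic pointwise rank of }V_Z,\qquad d(Z)=\dim\operatorname{im}(Z\to \operatorname{Alb}Z/T).$$
Always $r(Z)\le d(Z)$. In Cousin's example $r=1$ and $d=2$.

A *Shafarevich morphism* is a holomorphic surjection $s:X\to S_0$ with connected fibres onto a normal space such that:

- **(S1)** the fundamental group of each fibre has finite image in $\Gamma$;
- **(S2)** $s$ contracts every holomorphic map $Z\to X$ from a connected compact Kähler manifold with $\Gamma_Z$ finite.

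Its existence is necessary for holomorphic convexity of $X_\rho$ [CCE, §2].

**Theorem A.** *Let $\Gamma$ be linear. Assume that $X$ is projective, or that $\dim X=2$, or that $\Gamma$ is virtually nilpotent. More generally, it suffices that some finite intermediate covering of $X$ has a Shafarevich morphism. Let $Z\to X$ range over the holomorphic maps from connected compact Kähler manifolds with $\Gamma_Z$ abelian. The following are equivalent.*

*(a) $X_\rho$ is holomorphically convex.*

*(b) The $\Gamma_Z$-covering of every such $Z$ is holomorphically convex.*

*(c) $r(Z)=d(Z)$ for every such $Z$.*

*If these conditions fail, then $X$ contains an irreducible subvariety $W$ with $\Gamma_W$ virtually $\mathbb Z^b$, where*
$$1\le b\le 2\dim W-3.$$

On a surface the inequality forces $W=X$ and $b=1$. This gives the following corollary, which contains the theorems of [L2] and [Lin].

**Corollary B.** *A Galois covering of a compact Kähler surface that does not have two ends is holomorphically convex if its group is linear over fields of any characteristics.*

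By [W], this includes all metabelian coverings without two ends.

**Theorem C.** *Let $X$ be a projective manifold of any dimension, $p$ a prime and $N\ge1$. The covering defined by the intersection of the kernels of all representations $\pi_1(X)\to GL_N(K)$ with $\operatorname{char}K=p$ is holomorphically convex. In particular, if $\pi_1(X)$ embeds in such a group $GL_N(K)$, the universal covering of $X$ is holomorphically convex.*

### Sources of the method

Exhaustions built from harmonic maps come from [KR, E]. The gauge in §3 extends the one of Brudnyi used in [L2]. Applying a Lefschetz theorem for leaves to a minimal counterexample is an idea of Simpson [S2] and Eyssidieux [E]. Step 1 of Theorem 6 is inspired by Mok [M]. The independence statement in §8 is due to Kisilevsky [K]. We prove the versions that we need.

## 2. A Stein criterion

Complex spaces are reduced, and "psh" means plurisubharmonic. We use the following standard facts.

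- Steinness passes to closed subspaces and to unramified coverings. It is invariant in both directions under finite surjections.
- A space with a continuous strictly psh exhaustion is Stein. So is a space with a continuous psh function whose sublevel sets $\{\varphi<c\}$ are all Stein, since these form Runge pairs [N].
- Plurisubharmonicity can be tested on holomorphic discs [FN]. Germs of discs lift through proper surjections after a ramified base change.

Call a continuous function $\varphi\ge0$ a *quasi-exhaustion* if every connected component of every set $\{\varphi<c\}$ is relatively compact.

**Lemma 1.** *Let $\varphi$ be a psh quasi-exhaustion of $M$, and let $\Sigma\subsetneq M$ be a closed analytic subset.*

*(i) If $\Sigma$ is Stein and $\varphi$ is strictly psh off $\Sigma$, then $M$ is Stein.*

*(ii) If every point off $\Sigma$ lies on a nonconstant disc on which $\varphi$ is constant, then $M$ is not Stein.*

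*Proof.* (i) The subspace $\Sigma$ has a Stein neighbourhood [Siu]. So there is a smooth function $w$ on $M$ that is strictly psh near $\Sigma$. On a given component of $\{\varphi<c\}$, the function $w+C\varphi+(c-\varphi)^{-1}$ is a strictly psh exhaustion for large $C$. Hence all sublevel sets are Stein.

(ii) Suppose $M$ is Stein. Take $y\notin\Sigma$, a strictly psh function $w$, and a holomorphic function $h$ with $h|_\Sigma=0$ and $h(y)\neq0$. The component of $y$ in $\{\varphi=\varphi(y)\}$ is compact. On it, $w+\log|h|$ attains its maximum off $\Sigma$. This contradicts the maximum principle on a disc through that point. ∎

## 3. A psh quasi-exhaustion

An *arithmetic representation* is a finite list $\rho=(\rho_i)$ of representations over global fields $F_i$, whose characteristics may differ. After enlarging $F_i$, we take $\rho_i$ block upper triangular with absolutely irreducible diagonal blocks. Let $\sigma_i$ be its block diagonal part.

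**Proposition 2.** *Let $X$ be compact Kähler and $\rho$ arithmetic. There exist:*

- *a psh quasi-exhaustion $\varphi$ of $X_\rho$ and a closed analytic cone $\mathcal N\subset TX$;*
- *a generically finite surjection $X'\to X$ from a connected compact Kähler manifold;*
- *a smooth map $\Psi=(g,H,P)$ from the universal covering of $X'$ to a real vector space, where $H,P$ are defined on $X_\rho$, and $g=(g_1,\dots,g_q)$ consists of primitives of linearly independent holomorphic 1-forms on $X'$;*
- *a continuous equivariant map $u$ from $X_\rho$ to a product $B$ of buildings.*

*They have the following properties.*

1. *$\ker\partial\Psi\subset TX'$ is the preimage of $\mathcal N$. It is the kernel of a holomorphic map of vector bundles on $X'$.*
2. *Locally on $X'$, $\varphi$ is the sum of a continuous psh function and a smooth function with Levi form at least $\varepsilon|\partial\Psi|^2$, for some $\varepsilon>0$.*
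3. *$\varphi$ is a function of $(u,H,P)$. The map $u$ is constant on every connected analytic set on which $g$ is constant.*
4. *A subgroup fixing a point of $B$ has bounded image under every $\sigma_i$ at every non-archimedean place.*

*Proof.* We treat one representation over one field $F$. For a list, we add the functions $\varphi$, intersect the cones, take the product of the maps on a common $X'$, and discard linearly dependent forms. This preserves all the assertions.

Choose a nonempty finite set $\mathcal P$ of places, containing the archimedean ones, such that $\rho$ takes values in $GL_N(\mathcal O_{\mathcal P})$.

**Non-archimedean places.** Let $B$ be the product of the extended Bruhat–Tits buildings of the diagonal blocks at the non-archimedean places of $\mathcal P$. Then (4) holds.

An irreducible block fixes no point at infinity of its reduced building, and the Euclidean factor is handled by a harmonic 1-form. So there is an equivariant, locally Lipschitz harmonic map $u$ to $B$ ([GS, §7], [KS, §2]). By [GS, §§6–7], outside a closed set of Hausdorff codimension at least two, $u$ maps locally into an apartment and its coordinates $u_j$ are pluriharmonic.

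For each factor of $B$, the elementary symmetric functions of the forms $2\partial u_j$ are well-defined bounded holomorphic symmetric differentials. They therefore extend to $X$. The tuples of covectors with these symmetric functions form an analytic space that is finite over $X$. Let $X'$ be a Kähler resolution of a dominating component. This is the usual spectral covering.

On $X'$ the forms become global holomorphic forms $\eta_j$. Let $dg_1,\dots,dg_q$ be a basis of their span. Locally put $f=(\operatorname{Re}\int\eta_j)_j$. Off a closed set of codimension at least two, $u$ is locally $f$ followed by an isometric embedding. This has two consequences.

First, fix $o\in B$. On an apartment, $d(x,o)^2-|x|^2$ is convex by the CAT(0) inequality. So $d(u,o)^2-|f|^2$ is psh off the exceptional set. Being Lipschitz, it is psh everywhere.

Second, almost every small translate of a $C^1$ path in a coordinate ball misses the exceptional set. So the distance between the $u$-images of the endpoints is at most the length of the $f$-image of the path. This gives the assertion on $u$ in (3).

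**Archimedean places.** In characteristic $p$, omit this part and the terms involving $H$, $P$ and $\psi$. Otherwise let $\rho_\infty$ and $\sigma_\infty$ be the direct sums over all embeddings $F\to\mathbb C$.

The semisimple flat bundle $(E,D)$ of $\sigma_\infty$ has a block diagonal harmonic metric [Co, S1]. Let $H$ be its matrix in a flat frame. Write
$$D=\nabla+\theta+\theta^*,\quad D'=\nabla^{1,0}+\theta^*,\quad D''=\nabla^{0,1}+\theta,\quad D^c=D''-D',$$
where $\nabla$ is unitary and $\theta+\theta^*=-\frac12H^{-1}dH$. We use the same notation on $\operatorname{End}E$, which is graded by distance from the block diagonal.

The block unipotent group is contractible. So there is a smooth block unipotent matrix function $P=1+\sum_{k\ge1} P_k$ on $X_\rho$ with
$$P(\gamma x)=\rho_\infty(\gamma)P(x)\sigma_\infty(\gamma)^{-1}.$$
Then $\alpha=P^{-1}DP=\sum\alpha_k$ is an $\operatorname{End}E$-valued form on $X$, and $D\alpha+\alpha\wedge\alpha=0$.

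We can arrange that $D^c\alpha=0$. Suppose this holds in degrees below $k$. Then $D\alpha_k=-\sum_{i+j=k}\alpha_i\wedge\alpha_j$ is $D^c$-closed, so $D^c\alpha_k$ is $D$-closed. The $DD^c$-lemma [S1, Lemma 2.2] gives a section $\beta$ of degree $k$ with $D^c(\alpha_k+D\beta)=0$. Replace $P$ by $P(1+\beta)$ and continue.

Now $D'\alpha=D''\alpha=-\frac12\alpha\wedge\alpha$. Hence
$$(D''+\tfrac12\alpha)^2=0=(D'+\tfrac12\alpha)^2 .$$
So $\theta+\frac12\alpha^{1,0}$ is holomorphic for some holomorphic structure on $E$. Likewise $\theta^*+\frac12\alpha^{0,1}$ is antiholomorphic for some antiholomorphic structure. Since $\theta$ is block diagonal and $\alpha$ is strictly triangular, the conditions $\theta(\xi)=\alpha(\xi)=\alpha(\bar\xi)=0$ define the kernel of a holomorphic bundle map. They say exactly that $\partial(H,P)(\xi)=0$.

Define $\mathcal N$ by these conditions together with the vanishing of the symmetric differentials above. This gives (1).

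We next construct a psh function of $P$. On a disc with coordinate $z$, write $\theta=\vartheta\,dz$ and $L=\partial_z\partial_{\bar z}$. For a section $s$ of a harmonic bundle put
$$e(s)=|\nabla_zs|^2+|\nabla_{\bar z}s|^2+|\vartheta s|^2+|\vartheta^*s|^2,\qquad D'D''s=R(s)\,dz\wedge d\bar z .$$
Since $D'D''=-D''D'$,
$$R(s)=\nabla_z\nabla_{\bar z}s-\vartheta^*\vartheta s=\nabla_{\bar z}\nabla_zs-\vartheta\vartheta^*s.$$
Therefore $L|s|^2=e(s)+2\operatorname{Re}\langle R(s),s\rangle$. Applied to flat sections of $E$ and $E^*$, this shows that the Levi form of $\operatorname{tr}H+\operatorname{tr}H^{-1}$ is locally at least $\varepsilon|\theta|^2$. Using $|\partial_z|s|^2|^2\le2|s|^2e(s)$, we also get
$$L(1+|s|^2)^{1/2}\ \ge\ \tfrac12(1+|s|^2)^{-3/2}e(s)-|R(s)|.\tag{$*$}$$

Put $f_k=(1+|P_k|_H^2)^{1/2}$. We construct smooth functions $\psi_k\ge f_1,\dots,f_k$ satisfying
$$L\psi_k\ge\tfrac12\psi_k^{-3}\textstyle\sum_{j\le k}e(P_j).$$
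The equation $D^c\alpha=0$ gives $-2D'D''P=D^cP\wedge P^{-1}DP$. In degree one this says $R(P_1)=0$, so we take $\psi_1=f_1$. In degree $k$ the right side involves only the $P_j$ with $j<k$. Hence, for some constants $C$ and $m$,
$$|R(P_k)|\le C\psi_{k-1}^m\textstyle\sum_{j<k}e(P_j)\le 2C\,L(\psi_{k-1}^{m+4}).$$
By $(*)$, the function $\psi_k=\psi_{k-1}+2C\psi_{k-1}^{m+4}+f_k$ works. Let $\psi$ be the last $\psi_k$, and set
$$\varphi_0=d(u,o)^2+\operatorname{tr}H+\operatorname{tr}H^{-1},\qquad\varphi=\varphi_0+\psi .$$
Properties (2) and (3) follow.

**Quasi-exhaustion.** The group $GL_N(\mathcal O_{\mathcal P})$ is discrete in $\prod_{v\in\mathcal P}GL_N(F_v)$. So $\varphi_0$ is an exhaustion of $X_\sigma$.

A component of $\{\varphi<c\}$ therefore lies in a component $K$ of the preimage of a compact connected subcomplex of $X_\sigma$. The stabilizer $U$ of $K$ in $\operatorname{Gal}(X_\rho/X_\sigma)$ is finitely generated and unipotent, and it acts cocompactly on $K$.

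Products of $N$ strictly triangular matrices vanish. So the entries of $U$ lie in a finitely generated additive subgroup of $F$. In characteristic $p$ it follows that $U$ is finite and $K$ is compact. In characteristic zero it follows that $\rho_\infty(U)$ is discrete. On $K$ the matrices $H^{\pm1}$ are bounded, and $P(\gamma x)=\rho_\infty(\gamma)P(x)$ for $\gamma\in U$. Hence $\psi|_K$ is proper. ∎

**Example.** For $a\in H^1(X,\mathbb Z)$, consider the character $2^a:\pi_1(X)\to GL_1(\mathbb Q)$. The span of the $dg_j$ is then $\mathbb C\,a^{1,0}$, and $\mathcal N=\ker a^{1,0}$.

## 4. Null curves

In §§4–6, $S$ is a compact irreducible normal space in Fujiki's class $\mathcal C$. Thus it has a modification $X\to S$ with $X$ a compact Kähler manifold. This class is stable under images, subvarieties and finite coverings.

Let $\rho$ be an arithmetic representation of $\pi_1(S)$, and apply Proposition 2 on $X$. The function $\varphi$ is constant on the compact connected fibres of $X_\rho\to S_\rho$. So it descends to a psh quasi-exhaustion of $S_\rho$.

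A *null curve* is a nonconstant holomorphic disc in $S$ on whose lifts $\varphi$ is constant. By (1)–(3), this is equivalent to its local lifts to $X$ being tangent to $\mathcal N$. It is also equivalent to $\Psi$ being constant on its local lifts to $X'$.

Let $X'\to S'\to S$ be the Stein factorization, and let $M$ be the universal covering of $S'$. Null curves in $S'$ are defined in the same way. The map $\Psi$ is locally constant on the fibres of $X'\to S'$. Local primitives of $dg_j$, normalized to vanish on such a fibre, glue near that fibre and descend by normality. So $\Psi$ is a continuous map on $M$, and $g:M\to\mathbb C^q$ is holomorphic.

**Lemma 3.** *(i) Every irreducible $W\subset S'$ has a smooth dense Zariski open subset $W^\circ$ over which $\Psi$ is smooth and one of the following holds.*

- *Type I: $\partial\Psi$ is injective on $TW^\circ$, and $\varphi$ is strictly psh over $W^\circ$.*
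- *Type II: every point of $W^\circ$ lies on a null curve in $W^\circ$.*

*(ii) The preimage in $S_\rho$ of a closed analytic set $W\subset S$ is Stein if and only if $W$ contains no null curve.*

*Proof.* (i) Choose a connected compact manifold $Z$ with a holomorphic map to $X'$ whose image in $S'$ is $W$. Over a smooth Zariski open set $W^\circ$, the map $Z\to W$ is a submersion, so it has local holomorphic sections. Hence $\Psi$ is smooth over $W^\circ$. The rank of $\partial\Psi$ at a point of $W^\circ$ equals its rank on $Z$ at every point above it.

By (1), the locus in $Z$ where this rank drops is analytic. Over $W^\circ$ it is a union of fibres, so its image is a proper analytic subset of $W$. Remove that image. Then $\ker\partial\Psi$ is a holomorphic subbundle of $TW^\circ$. If it is zero, use (2). Otherwise integrate its local sections.

(ii) We may work on $S'$. If $W$ has no null curve, all its irreducible subvarieties have type I. Lemma 1(i) and induction on dimension show that its preimage is Stein. If $W$ contains a null curve, the Zariski closure of that curve has type II, and Lemma 1(ii) applies. ∎

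## 5. Critical coverings

Call $(S,\rho)$ *critical* if $S_\rho$ is not Stein, but the preimage of every proper closed analytic subset of $S$ is Stein. This depends only on $\ker\rho$, and it is preserved by passing to finite coverings of $S$.

For arithmetic $\rho$, Lemma 3 says that in a critical pair **null curves pass through all general points, but no null curve lies in a proper subvariety**.

**Lemma 4.** *Let $M$ be the universal covering of a compact connected normal space of dimension $n>q$. Let $g:M\to\mathbb C^q$ be holomorphic, with $g\circ\gamma-g$ constant for every deck transformation $\gamma$. Suppose that every irreducible component of every fibre contains a smooth point of $M$ at which $g$ is a submersion. Then the fibres of $g$ are connected.*

*Proof.* **Local step.** We show that $g$ is open, and that each $x\in M$ has a neighbourhood $O$ on which $g$ has connected fibres.

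Assume $g(x)=0$. The fibres have pure dimension $n-q$, so $g$ can be completed to a finite open germ $\pi=(g,h):(M,x)\to(\mathbb C^n,0)$. By hypothesis, $\pi$ is étale at the general point of each component of $g^{-1}(0)$. So its branch locus lies in a hypersurface $\Xi$ that does not contain $\{0\}\times\mathbb C^{n-q}$.

Change $h$ linearly and apply Weierstrass preparation. We obtain a finite map $\pi:O\to\Omega\times\Delta$, where $O$ is connected, $\Omega\subset\mathbb C^{n-1}$ is a polydisc and $\Delta$ is the unit disc. The hypersurface $\Xi$ is finite over $\Omega$ and lies in $\Omega\times\frac12\Delta$. The $g_j$ are among the coordinates of $\Omega$.

Off the discriminant in $\Omega$, the complement of $\Xi$ is a bundle of punctured discs with the section $w\mapsto(w,\frac34)$. The fundamental group of this bundle surjects onto $\pi_1((\Omega\times\Delta)\setminus\Xi)$, where the loops of the section become trivial. So the latter group is generated by loops in one general fibre. By normality, $O\setminus\pi^{-1}\Xi$ is connected. Hence $C_w=\pi^{-1}(\{w\}\times\Delta)$ is connected for general $w$.

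Every $C_w$ deformation retracts onto its compact part over $\frac34\overline\Delta$. Since $\pi$ is proper and open, a disconnection of that part would persist for nearby $w$. So all $C_w$ are connected. Thus $O\to\Omega$ is open with connected fibres, and so is $g|_O$.

**Global step.** Give $M$ an invariant length metric. By cocompactness there is $\delta>0$ such that every ball $B(x,3\delta)$ lies in such a set $O$. By openness and cocompactness there is $\varepsilon>0$ with $g(B(x,\delta))\supset B(g(x),\varepsilon)$ for all $x$.

Let $[x]$ be the connected component of $x$ in its fibre. For $|w|<\varepsilon$, put $T_w[x]=[x']$, where $x'\in B(x,\delta)$ and $g(x')=g(x)+w$. Any point of $B(x,3\delta)$ with this $g$-value gives the same component. So $[x']$ is locally constant as $x$ moves in its fibre, and $T_w$ is well defined. For the same reason, $T_wT_{w'}=T_{w+w'}$ for small $w,w'$.

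The formula $T_w=(T_{w/m})^m$, with $m$ large, extends this to an action of $\mathbb C^q$ on the set of components. The orbits have open preimages in $M$, so there is only one orbit. Since $T_w$ adds $w$ to the value of $g$, each fibre has exactly one component. ∎

**Lemma 5.** *Let $(S,\rho)$ be critical, with $\rho$ arithmetic.*

*(i) $dg_1\wedge\dots\wedge dg_q\ne0$, and $q<\dim S$.*

*(ii) There is a finite index subgroup $\Lambda\subset\pi_1(S)$ such that every $\sigma_i([\Lambda,\Lambda])$ is bounded at every non-archimedean place.*

*Proof.* (i) Let $dg_1,\dots,dg_k$ be a maximal generically independent subfamily, and suppose $k<q$. Then $dg_{k+1}=\sum_{j\le k} m_j\,dg_j$ for meromorphic functions $m_j$ on $X'$, not all constant. Differentiating gives $\sum dm_j\wedge dg_j=0$. Contracting with a vector $\xi$ tangent to a null curve at a general point gives $dm_j(\xi)=0$. So null curves lie in level sets of a nonconstant meromorphic function, which is impossible. Finally, $q<\dim S$ because $g$ is constant on null curves.

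(ii) Choose a proper analytic subset $\Sigma\subset S'$ off which $S'$ is smooth, $g$ is a submersion, and null curves pass through every point. Let $\widehat\Sigma\subset M$ be its preimage. Write $N_x=\Psi^{-1}(\Psi(x))$.

*Claim: no germ $(N_x,x)$ is contained in $\widehat\Sigma$.*

Suppose that one is. By Lemma 3, $\Sigma$ has a finite filtration by closed analytic sets whose successive differences are manifolds on which $\partial\Psi$ is injective. After moving $x$ within $N_x$, we may assume that $N_x$ lies in one such manifold near $x$. In coordinates $z$ on this manifold centred at $x$,
$$|\Psi-\Psi(x)|^2=\operatorname{Re}Q(z)+2|\partial\Psi_x(z)|^2+O(|z|^3),$$
where $Q$ is a holomorphic quadratic form. So $\operatorname{Re}Q<0$ on $N_x\setminus\{x\}$ near $x$.

Extend $Q$ holomorphically to a neighbourhood of $x$ in $M$. Embed this neighbourhood in an affine space with coordinates $\zeta$, and let $K$ be its intersection with a small closed ball about $x$. Choose $y\notin\widehat\Sigma$ close to $x$. By continuity of $\Psi$, we have $\operatorname{Re}Q<\operatorname{Re}Q(y)$ on $N_y\cap\partial K$.

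Take $h$ holomorphic near $K$, vanishing on $\widehat\Sigma$, with $h(y)\ne0$. For small $\varepsilon>0$, the function
$$\operatorname{Re}Q+\varepsilon(\log|h|+|\zeta|^2)$$
attains its maximum on $N_y\cap K$ at a point outside $\partial K\cup\widehat\Sigma$. A null curve through that point lies in $N_y$. This contradicts strict plurisubharmonicity and proves the claim.

Apply the claim at a point lying on only one irreducible component of its $g$-fibre. It shows that this component is not contained in $\widehat\Sigma$. So Lemma 4 applies, and $g$ has connected fibres. By (3), $u$ is constant on them.

Commutators in $\pi_1(S')$ preserve $g$, so they fix the image of $u$ pointwise. Let $\Lambda$ be the image of $\pi_1(S')$ and use (4). ∎

**Theorem 6.** *If $(S,\rho)$ is critical and $\rho$ is arithmetic, then the image $\Gamma$ of $\rho$ is virtually abelian.*

*Proof.* It suffices to treat the image $\Gamma_i$ of each $\rho_i$. We may pass to finite intermediate coverings. We may also append to $\rho$ any representation of $\Gamma$ over a global field, since this does not change $S_\rho$.

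**Step 1: $\Gamma_i$ is virtually solvable.** In characteristic $p$, Lemma 5(ii) shows that $\sigma_i([\Lambda,\Lambda])$ is finite. A finitely generated group with finite commutator subgroup is virtually abelian. So $\Gamma_i$ is virtually solvable.

In characteristic zero, suppose that it is not. After passing to a finite covering, $\Gamma$ maps Zariski densely to a connected, absolutely simple adjoint group $G$ over a number field $F$. Append the resulting adjoint representation $\tau$.

The group $\tau([\Lambda,\Lambda])$ is absolutely irreducible, and it is bounded at each non-archimedean place $v$. By Burnside's theorem, its $\mathcal O_v$-span is a lattice in the matrix algebra. The group $\tau(\Lambda)$ normalizes this lattice and has determinant one, so it is bounded at $v$. Thus $\tau(\Gamma)$ is discrete in the product of the archimedean groups. Consequently the harmonic metric $H_\tau$ is a proper, nonconstant, real analytic map on $X_\tau$.

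We show that on a dense open set, the real kernel of $dH_\tau$ equals the complex kernel of the Higgs field $\theta_\tau$. Fix an embedding of $F$, with Higgs field $\theta\not\equiv0$. Where $\theta$ has maximal rank, $\mathfrak a=\theta(TX)$ is a holomorphic bundle of commuting, traceless endomorphisms. If $dH(\xi+\bar\xi)=0$, then $\theta(\xi)=-\theta(\xi)^*$. So it suffices to prove that $\mathfrak a\cap\mathfrak a^*=0$ on a dense open set.

Otherwise, on some open set, $\mathfrak a\cap\mathfrak a^*$ has a nonzero smooth Hermitian section $s$ with constant eigenvalue multiplicities. It commutes with $\mathfrak a$ and $\mathfrak a^*$. Moreover $\nabla^{0,1}s$ has values in $\mathfrak a$, and $\nabla^{1,0}s$ has values in $\mathfrak a^*$. So $[s,\nabla s]=0$.

It follows that the spectral projections of $s$ are $\nabla$-parallel. They commute with $\theta$ and $\theta^*$, so they are flat. They are not scalar, because $\operatorname{tr}s=0$. By real analyticity they extend to elements of the space $\mathcal Z$ of flat endomorphisms on the universal covering that commute everywhere with $\theta$ and $\theta^*$.

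The space $\mathcal Z$ is invariant under the monodromy, hence under $G(\mathbb C)$. Its elements are $\nabla$-parallel, so the monodromy acts unitarily on it. By Schur's lemma, the simple group $G(\mathbb C)$ acts nontrivially on $\mathcal Z$, hence through a closed embedding. So the monodromy is bounded in $G(\mathbb C)$. This forces $\theta=0$, a contradiction.

Now let $k\ge1$ be the generic rank of $\theta_\tau$, attained on a Zariski open set $X^\circ_\tau$. Choose a point $y$ at which $dH_\tau$ has rank $2k$ and through which a null curve passes. Put
$$Y=\{x\in X_\tau: H_\tau(x)=H_\tau(y),\ \operatorname{rank}dH_\tau(x)=2k\}\subset X_\tau^\circ .$$
By the constant rank theorem, $Y$ is a submanifold with tangent spaces $\ker\theta_\tau$. So it is a complex submanifold of codimension $k$. It is semianalytic and relatively compact, so it has finite volume.

It is also closed in $X^\circ_\tau$. Indeed, $\ker\theta_\tau$ is a regular foliation there, and $H_\tau$ factors locally through a transversal. In this transversal, $Y$ corresponds to a discrete semianalytic set, which is locally finite.

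Bishop's theorem [B] says that a pure-dimensional analytic set of finite volume in the complement of an analytic set has analytic closure. So $\overline Y$ is a compact analytic set of codimension $k$. It contains the null curve through $y$, which contradicts criticality.

**Step 2: $\Gamma_i$ is virtually nilpotent.** We may now assume that $\rho_i$ is triangular, and that each quotient of two distinct diagonal characters has infinite order. If $H^1(\Gamma_i,\chi)=0$ for all such quotients $\chi$, then $\rho_i$ is a direct sum of unipotent representations twisted by characters. In that case $\Gamma_i$ is nilpotent.

Otherwise $H^1(X,\chi)\neq0$ for a character $\chi$ of $\Gamma_i$ of infinite order. Delzant's theorem [De], valid in every characteristic, says that such a character factors through the orbifold fundamental group of the base of a holomorphic fibration $X\to C$ onto a curve. Choose a nonzero $a:\Gamma_i\to\mathbb Z$ that factors through $\chi$. Then $a^{1,0}$ is pulled back from $C$. After appending $2^a$, the null curves lie in fibres of $X\to C$, a contradiction.

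**Step 3: $\Gamma_i$ is virtually abelian.** We may assume that $\Gamma_i$ is torsion-free and nilpotent. Append $2^a$ for $a$ in a basis of $H^1(\Gamma_i,\mathbb Z)$. Then $H^1(\Gamma_i,\mathbb C)$ embeds in $V\oplus\overline V\subset H^1(X',\mathbb C)$, where $V$ is the span of the $dg_j$.

By Lemma 5(i) and integration against a power of the Kähler form, the map $\bigwedge^\bullet(V\oplus\overline V)\to H^\bullet(X',\mathbb C)$ is nonzero in degree $2q$. Every nonzero ideal of an exterior algebra contains its top degree, so this map is injective.

Hence $\bigwedge^2H^1(\Gamma_i,\mathbb C)\to H^2(\Gamma_i,\mathbb C)$ is injective. Its kernel is dual to $(\gamma_2\Gamma_i/\gamma_3\Gamma_i)\otimes\mathbb C$, where $\gamma_\bullet$ is the lower central series. For a torsion-free nilpotent group, this space vanishes only if the group is abelian. ∎

## 6. Arbitrary fields

Let $R$ be a finitely generated domain. A *specialization* is a homomorphism from $R$ to a global field of the same characteristic.

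**Lemma 7.** *Let $\Lambda\subset GL_N(R)$ be finitely generated.*

*(i) An element of infinite order keeps infinite order under some specialization.*

*(ii) If all specializations of $\Lambda$ are virtually abelian, then so is $\Lambda$.*

*Proof.* We may enlarge $R$ by adjoining finitely many eigenvalues, inverses and entries of base changes.

Given finitely many units $\lambda_j$ that are not roots of unity, some specialization sends none of them to a root of unity. In characteristic zero, the algebraic $\lambda_j$ cause no difficulty. We choose a $\overline{\mathbb Q}$-point of $\operatorname{Spec}R$ at which $|\lambda_j|\ne1$ for all the transcendental ones. In characteristic $p$, we take the generic point of a curve in $\operatorname{Spec}R$ on which every $\lambda_j$ is nonconstant.

This proves (i), unless some power of the element is a nontrivial unipotent matrix in characteristic zero. In that case it suffices to keep this power nontrivial.

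For (ii), call a matrix *neat* if no quotient of two distinct eigenvalues is a root of unity and, in characteristic $p$, the matrix is diagonalizable. Every invertible matrix has a neat power. A neat matrix is a polynomial in each of its positive powers. A suitable specialization preserves the neatness of finitely many matrices and the nontriviality of a given commutator. Thus two noncommuting neat elements yield a specialization that is not virtually abelian.

Suppose that $\Lambda$ is not virtually abelian. If it contains a nonabelian free group, such a pair exists. Otherwise, by the Tits alternative, we may pass to a triangular subgroup of finite index whose diagonal entries generate a torsion-free group. In characteristic zero all its elements are neat, and we are done.

In characteristic $p$, let $U$ be its unipotent subgroup. It is the normal closure of a finite set, since $\Lambda/U$ is finitely generated abelian. Suppose that every element of $\Lambda$ had a power centralizing $U$. Then $\Lambda$ would act on $U$ through a finitely generated solvable torsion group, which is finite. So $U$ would be finitely generated, hence finite, and $\Lambda$ would be virtually abelian.

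Therefore some neat $\gamma$ does not commute with some $\delta\in U$. Specialize so that this remains true. Then no power of $\gamma$ centralizes the image of $U$. That image is therefore an infinite torsion group, which cannot lie in a finitely generated virtually abelian group. ∎

**Theorem 8.** *Let $\rho:\pi_1(S)\to\Gamma$ have linear image. If $S_\rho$ is not Stein, there is an irreducible $W\subset S$ such that $(W^\nu,\rho)$ is critical and $\Gamma_W$ is virtually abelian.*

*Proof.* Each factor of $\rho$ is defined over a finitely generated domain. For every specialization of every factor, fix the data of Proposition 2 on one Kähler modification $X\to S$.

Closed analytic subsets of $\mathbb P(TX)$ satisfy the descending chain condition. So there is a finite list $\tau$ of specializations whose cone $\mathcal N$ does not change when the list is enlarged. All finite lists $\tau'\supset\tau$ then have the same null curves.

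The space $S_\tau$ is not Stein, because $S_\rho$ covers it. By Lemma 3 there is a null curve. Let $W$ be a minimal subvariety containing one. By Lemma 3 again, $(W^\nu,\tau')$ is critical for every $\tau'\supset\tau$. By Theorem 6, all the groups $\tau'(\pi_1W^\nu)$ are virtually abelian. Lemma 7(ii), applied to each factor, shows that $\Gamma_W$ is virtually abelian.

By Lemma 7(i) and induction on the rank of the kernel, some $\tau'\supset\tau$ has finite kernel on $\Gamma_W$. The $\rho$-covering of $W^\nu$ is then finite over its $\tau'$-covering, so it is critical too. ∎

## 7. Proof of Theorem A

**(a) ⇒ (b).** The covering of $Z$ is a component of $Z\times_XX_\rho$, which is proper over $X_\rho$.

**(b) ⇒ (c).** Let $Z\to S\to\operatorname{Alb}Z/T$ be the Stein factorization. A basis $(a_j)$ of $H^1(\Gamma_Z,\mathbb Z)$ comes from $\operatorname{Alb}Z/T$. So $\tau=(2^{a_j})$ is an arithmetic representation of $\pi_1(S)$. By (b), $S_\tau$ is holomorphically convex.

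On a compact irreducible subvariety of $S_\tau$, the pluriharmonic primitives of the $a_j$ are constant. So $V_Z$ vanishes on its image in $\operatorname{Alb}Z/T$, and on the subtorus generated by that image. By maximality of $T$, the subvariety is a point. Hence $S_\tau$ is Stein.

If $r(Z)<d(Z)=\dim S$, the common kernel of $V_Z$ would give null curves in $S$. This contradicts Lemma 3.

**Failure of (a) implies failure of (c).** After passing to a finite covering, assume that a Shafarevich morphism $s$ exists.

Each fibre of $s$ has a saturated neighbourhood whose fundamental group has finite image in $\Gamma$. Finitely many of these neighbourhoods cover $X$. Since $\Gamma$ is residually finite, some normal subgroup of finite index meets these finite groups trivially. Replace $X$ by the corresponding covering, and $s$ by the Stein factorization $X\to S$. Now $\rho$ factors through $\pi_1(S)$, and $X_\rho\to S_\rho$ is proper.

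If (a) fails, then $S_\rho$ is not Stein. Take $W\subset S$ from Theorem 8; its dimension is positive. Let $W_1\to W^\nu$ be a finite covering with monodromy group $A\cong\mathbb Z^b$. It is critical for the list $(2^{a_j})$, where $(a_j)$ is a basis of $H^1(A,\mathbb Z)$. On a Kähler modification $W_2\to W_1$, let $V$ be the span of the $a_j^{1,0}$. Lemma 5(i) gives
$$q:=\dim V<\dim W.$$

Let $Z$ be a Kähler resolution of a component of $X\times_SW_2$ that dominates $W_2$. Then $\Gamma_Z$ has finite index in $A$, so $r(Z)\le q$. The components of the general fibres of $Z\to\operatorname{Alb}Z/T$ have trivial monodromy, so they map to points of $S$ by (S2). Therefore
$$d(Z)\ge\dim W>r(Z),$$
and (c) fails.

Note that $\Gamma_Z$ is free abelian, and that $Z$ is generically finite over its image in $X$. In particular, $Z$ is projective if $X$ is.

**The bound on $b$.** By (S2) we have $b\ge1$. The map $a\mapsto a^{1,0}$ embeds $H^1(A,\mathbb R)$ in $V$, so $b\le2q$. If $b=2q$, the periods of $V$ form a lattice. They then define a nonconstant map from $W_2$ to a torus whose fibres contain the null curves. This contradicts criticality.

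So $b\le2q-1\le2\dim W-3$. The image of $Z$ in $X$ has dimension at least $\dim W$, and its monodromy is virtually $\mathbb Z^b$. It is the required subvariety.

**Existence of $s$.** It remains to check the three stated cases.

*Projective $X$.* For one representation, $s$ exists by [BBT, Theorem 1.3] in characteristic zero (take the coarse space), and by [DY, Theorem A] in characteristic $p$. For several factors, take the Stein factorization of the product map.

*Virtually nilpotent $\Gamma$.* After passing to a finite covering, $\Gamma$ is a group of unipotent integer matrices. In §3 we then have $D=d$ and $d^c\alpha=0$. So $\alpha=h+d^c\beta$ with $h$ harmonic.

For a holomorphic map $Z\to X$ with $Z$ compact Kähler, we have $\alpha|_Z=0$ if and only if $h|_Z=0$. Indeed, a $d^c$-exact harmonic form vanishes. Conversely, if $h|_Z=0$, induction on $k$ gives $dd^c\beta_k|_Z=d\alpha_k|_Z=0$, hence $\alpha_k|_Z=0$.

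Let $T'$ be the largest subtorus of $\operatorname{Alb}X$ on which $h$ vanishes. Let $s$ be the Stein factorization of $X\to\operatorname{Alb}X/T'$. Then $P$ is locally constant on the fibres of $s$, which gives (S1). If $\Gamma_Z$ is finite, then $\varphi$ is constant on a compact lift of $Z$, so $\alpha|_Z=0$. This gives (S2).

*Non-projective surfaces.* We may assume that $X$ is minimal and $\Gamma$ is infinite. In algebraic dimension zero, $X$ is a torus or a K3 surface, and the previous case applies. Otherwise there is an elliptic fibration $X\to C$ whose fibres contain all the curves of $X$.

If the general fibre has finite monodromy, then so does every fibre, and we take $s$ to be this fibration. If not, every fibre is a multiple of a smooth elliptic curve, since any other singular fibre forces $\pi_1(X)=\pi_1^{\rm orb}(C)$ [FM, §II.2]. Every curve then has infinite monodromy, and we take $s=\mathrm{id}$. ∎

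## 8. Proof of Theorem C

Let $\Gamma$ be the Galois group of the covering. It is linear. Indeed, the representations at the finitely many generic points of the scheme $\operatorname{Hom}(\pi_1X,GL_N)_{\mathbb F_p}$ already cut out the given kernel.

Suppose that the covering is not holomorphically convex. By §7 there is a morphism $Z\to X$ from a projective manifold with $A=\Gamma_Z$ free abelian and $r(Z)<d(Z)$. Put
$$J=\ker\big(H_1(Z,\mathbb Q)\to A\otimes\mathbb Q\big).$$
We show that $J=H_1(T,\mathbb Q)$ for an abelian subvariety $T\subset\operatorname{Alb}Z$. Then $V_Z$ consists of all the 1-forms of $\operatorname{Alb}Z/T$. This gives $r(Z)=d(Z)$, a contradiction.

**Step 1: $p$-adic independence.** Let $F$ be a global field of characteristic $p$ and $v$ a place. Let $U_v=1+\mathfrak m_v\subset F_v^*$, which is a torsion-free $\mathbb Z_p$-module. We claim that $E\otimes\mathbb Z_p\to U_v$ is injective for every finitely generated subgroup $E\subset F^*\cap U_v$.

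The group $F^*\cap U_v$ embeds in the divisor group, so it is free abelian. We may therefore replace $E$ by its saturation in this group. The extension $F_v/F$ is separable, so an element of $E$ that is a $p$-th power in $U_v$ is a $p$-th power in $E$. Thus $E/E^p\to U_v/U_v^p$ is injective. Since $U_v$ is torsion-free, the claim follows.

**Step 2: a profinite description of $J$.** Let $\Pi$ be the profinite completion of $\pi_1(X)$. Let $\Pi_0$ be the intersection of the kernels of all continuous homomorphisms $\Pi\to GL_N(\mathbb F_{p^m}[[t]])$ with $m\ge1$. It is invariant under all continuous automorphisms of $\Pi$.

The map $\pi_1(X)\to\Pi/\Pi_0$ factors through $\Gamma$. Let $\overline A$ be the closure of the image of $A$, and let $\overline A_p$ be its maximal pro-$p$ quotient. We claim that the surjection $A\otimes\mathbb Z_p\to\overline A_p$ is injective.

By Lemma 7(i), finitely many specializations $\tau_j:\Gamma\to GL_N(F)$ are jointly injective on $A$. Enlarge $F$ so that each $\tau_j(A)$ is triangularizable. Unipotent matrices have finite order, so the diagonal characters $\chi:A\to F^*$ are jointly injective as well.

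Choose a place $v$ such that every $\tau_j(\Gamma)$ lies in $GL_N(\mathcal O_v)$, where $\mathcal O_v\cong\mathbb F_{p^m}[[t]]$. The $\tau_j$ extend continuously to $\Pi/\Pi_0$. So the characters $\chi^{p^m-1}$ extend to continuous maps $\overline A_p\to U_v$. By Step 1 they are jointly injective on $A\otimes\mathbb Z_p$. This proves the claim. Consequently
$$J\otimes\mathbb Q_p=\ker\big(H_1(Z,\mathbb Q_p)\to\overline A_p\otimes_{\mathbb Z_p}\mathbb Q_p\big).$$

**Step 3: Galois invariance.** The morphism $Z\to X$ and a base point are defined over a finitely generated field $k\subset\mathbb C$. The group $\operatorname{Gal}(\bar k/k)$ acts compatibly on the two profinite fundamental groups, and it preserves $\Pi_0$. By Step 2, $J\otimes\mathbb Q_p$ is a Galois-stable subspace of the rational Tate module $H_1(\operatorname{Alb}Z,\mathbb Q_p)$.

Faltings' theorem over finitely generated fields [FW, Chapter VI] says that this module is semisimple, with commutant $\operatorname{End}_k(\operatorname{Alb}Z)\otimes\mathbb Q_p$. So $J\otimes\mathbb Q_p$ is the image of an element $e$ of that algebra.

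The condition that an endomorphism has image in $J$ is linear over $\mathbb Q$. Hence $e$ is a $\mathbb Q_p$-linear combination of endomorphisms $e_j$ of $\operatorname{Alb}Z$ whose images in rational homology lie in $J$. The abelian subvariety $T=\sum_je_j(\operatorname{Alb}Z)$ then satisfies $H_1(T,\mathbb Q)=J$. ∎
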